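\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\IR}{\mathbb R}\newcommand{\IT}{\mathbb T}\newcommand{\IP}{\mathbb P}
\newcommand{\IE}{\mathbb E}\newcommand{\IF}{\mathbb F}\newcommand{\IX}{\mathbb X}
\newcommand{\cD}{\mathcal D}\newcommand{\cN}{\mathcal N}\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}\newcommand{\cT}{\mathcal T}\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\curl}{curl}

\title{The primitive equations are globally controllable by the wind}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
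The three-dimensional viscous primitive equations are considered under a rigid lid, with no forcing other than a wind stress on an arbitrarily small open part of the surface. We show that this stress steers any initial state exactly onto any unforced trajectory in arbitrarily short time. Moreover, nine fixed wind profiles suffice to come arbitrarily close to any prescribed state. Consequently, the primitive equations with stochastic wind driven boundary conditions are irreducible when these profiles are driven by independent Brownian motions. No smallness of the data is assumed.
\end{abstract}
\maketitle

\section{Introduction}

Let $\cD=\IT^2\times(-h,0)$, where $\IT^2=(\IR/\mathbb Z)^2$ and $h>0$. The horizontal velocity $v\colon(0,T)\times\cD\to\IR^2$ and the surface pressure $p_s\colon(0,T)\times\IT^2\to\IR$ of an isothermal ocean obey the primitive equations
\begin{equation}\label{eq:pe}
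\left\{\begin{aligned}
\partial_tv+v\cdot\nabla_Hv+w(v)\partial_zv-\Delta v+\nabla_Hp_s&=0,\\
\dv_H\overline v&=0,\\
v(0)&=v_0,
\end{aligned}\right.
\end{equation}
with $\overline v=\frac1h\int_{-h}^0v\,dz$ and $w(v)=-\int_{-h}^z\dv_Hv\,dz'$. The atmosphere acts through the wind stress $g$ in the boundary conditions
\begin{equation}\label{eq:bc}
\partial_zv=g\ \text{ on }\Gamma_u=\IT^2\times\{0\},\qquad \partial_zv=0\ \text{ on }\Gamma_b=\IT^2\times\{-h\}.
\end{equation}
For a stress that is white in time, local solutions were constructed by Binz, Hieber, Hussein and Saal \cite{BHHS}. Z\"ochling \cite{Z} obtained global solutions for finitely many smooth wind profiles.

This article asks which states of the ocean the wind can produce. It is the form which J.-L. Lions' question on the global controllability of viscous flows, see \cite{L}, takes for this model. For every nonempty open set $\omega\subset\IT^2$, every $T>0$ and initial data of any size, we prove the following.
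\begin{enumerate}
\item A stress supported in $\omega$ brings the solution at time $T$ \emph{exactly} onto any given unforced trajectory, for instance to rest (Theorem~\ref{thm:exact}).
\item There are \emph{nine} smooth profiles supported in $\omega$ whose amplitudes suffice to bring the solution arbitrarily close to any state (Theorem~\ref{thm:nine}).
\item If these amplitudes are independent white noises, then the solution at time $T$ lies in any given nonempty open set with positive probability (Theorem~\ref{thm:support}).
\end{enumerate}

Global controllability is usually obtained by flushing the fluid through the control region. Here no fluid crosses the surface. The stress cannot be traded for a body force in a larger domain either, because the constraint in \eqref{eq:pe} involves the depth. Our strategy has four parts.

First, we drop the constraint on $\omega$, so that water may cross the surface there. A strong converging flow then expels most of the water column below $\omega$, and it can be refilled with water of prescribed velocity. Together with the return method of Coron and Coron--Fursikov \cite{C,CF}, this controls the whole ocean.

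Secondly, we seal the surface again. A suitable wind pattern of wavelength $\delta$ creates a layer of depth $\delta$ with velocities of order $1/\delta$, which carries a mass flux of order one. The water that would have crossed the surface is transported in this layer. An oscillating flux would drive a vertical velocity of order $1/\delta$ at all depths, so we use a pattern whose oscillating flux is solenoidal. Its mean flux comes from a resonant triad.

Thirdly, we pass from approximate to exact controllability. We do not know whether the linearized equation is controllable by the stress. The stress observes only the surface value of the adjoint state $\varphi$, and the pressure leaves $\partial_z^2\varphi|_{\Gamma_u}$ undetermined. We recover this missing observation from the quadratic interaction of two small oscillating winds. The use of higher order terms goes back to Coron and Cr\'epeau \cite{CC}, the iteration follows Lebeau and Robbiano \cite{LR}, and analyticity is used as in \cite{EMZ}.

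Finally, a stress $G(x)$ oscillating rapidly in time acts on the interior like the stress $-\dv_H(G\otimes G)$. This gives a boundary version of the method of Agrachev and Sarychev \cite{AS} and reduces the control to nine profiles.

The mathematical theory of \eqref{eq:pe} begins with Lions, Temam and Wang \cite{LTW}, and global strong solutions are due to Cao and Titi \cite{CT}. Boulvard, Gao and Nersesyan \cite{BGN} proved approximate controllability of the primitive equations by a finite-dimensional source acting in the whole volume. We know of no earlier global controllability result for these equations with the wind as control.

For the Navier--Stokes equations there has been major recent progress. Global controllability is studied in \cite{NS1,NS2,NS3}, and finitely many localized body forces in \cite{NS4}; see also \cite{R}. Closest to our second step is \cite{NS3}, which treats tangential boundary controls. The device of small steady wall layers, absorbed by Hardy's inequality and applied in finitely many steps, appears there, and we claim no priority for it. These works concern the non-hydrostatic equations, and their results are not used below.

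Section~\ref{sec:form} fixes the setting. Sections~\ref{sec:lin} and~\ref{sec:stoch} contain the linear deterministic and stochastic theory. The main results are stated and proved in Section~\ref{sec:main}.

\section{Formulation of the controlled primitive equations}\label{sec:form}

We write $x=(x_1,x_2)$ for the horizontal variable, $e_1,e_2$ for the horizontal unit vectors, and $a^\perp=(-a_2,a_1)$. For smooth fields, whether or not they satisfy the constraint, set
\begin{gather*}
N(u,u')=u\cdot\nabla_Hu'+w(u)\partial_zu',\qquad \cN(u)=\partial_tu-\Delta u+N(u,u),\\
\cL_U\phi=\partial_t\phi-\Delta\phi+N(U,\phi)+N(\phi,U).
\end{gather*}
The hydrostatic Helmholtz projection $\IP u=u-\nabla_H\Delta_H^{-1}\dv_H\overline u$ is orthogonal, and its kernel consists of the $z$-independent gradients. Thus \eqref{eq:pe} says that $\IP\cN(v)=0$ and $\IP v=v$.

As in \cite{Z}, we work with additional horizontal regularity. Let
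\[
H=\{v\in L^2_zH^2_x:\IP v=v\},\quad H_+=H\cap L^2_zH^3_x,\quad H_1=\{v\in H_+:\partial_zv\in L^2_zH^2_x\},
\]
and let $H_{-1}$ be the dual of $H_1$ with pivot space $H$. Denoting by $(\cdot,\cdot)$ the scalar product of $H^2(\IT^2)$, define for $\phi\in H_1$
\begin{gather*}
\langle Au,\phi\rangle=\int_{-h}^0(\nabla u,\nabla\phi)\,dz,\qquad \langle Bg,\phi\rangle=(g,\phi|_{\Gamma_u}),\\
\langle F(u,u'),\phi\rangle=\int_{-h}^0\sum_{i=1,2}(\partial_i(u_iu'),\phi)-(w(u)u',\partial_z\phi)\,dz.
\end{gather*}
For smooth $u,u'\in H$ one has $F(u,u')=\IP N(u,u')$. On a time interval we use
\[
\IE_0=L^2_tH_{-1},\qquad \IE_1=C_tH\cap L^2_tH_1\cap H^1_tH_{-1},\qquad \IF=L^\infty_tH\cap L^2_tH_+ .
\]
The product estimates in $H^2(\IT^2)$ and $H^3(\IT^2)$, the embedding $H_1\hookrightarrow L^\infty_zH^2_x$ and the bound $\|w(u)\|_{L^\infty_zH^2_x}\le C\|u\|_{H_+}$ give
\begin{equation}\label{eq:bil}
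\|F(u,u')\|_{\IE_0}\le C_h\|u\|_\IF\|u'\|_\IF ,
\end{equation}
where $C_h$ depends only on $h$. For $g\in L^2_tH^2_x$ and $v_0\in H$, a \emph{solution} of \eqref{eq:pe}--\eqref{eq:bc} is a function $v\in\IE_1$ with
\[
\partial_tv+Av+F(v,v)=Bg,\qquad v(0)=v_0 .
\]
Replacing $\phi$ by $(1-\Delta_H)^{-2}\phi$ shows that this is the usual weak formulation. We call $v$ \emph{unforced} if $g=0$. Unforced solutions are extended evenly to the \emph{doubled torus} $\IT^2\times\IR/2h\mathbb Z$.

\begin{lemma}\label{lem:smooth}
An unforced solution extends to all $t>0$ and is real analytic in $(t,x,z)$ on the doubled torus for $t>0$.
\end{lemma}

\begin{proof}
Weak solutions on the doubled torus satisfying the energy inequalities are smooth for all $t>0$ by Li and Titi \cite[Section 3]{LT}, and our solutions satisfy the energy equality. For analyticity we follow \cite{FT}. On the doubled torus $w$ is a Fourier multiplier of order one, so
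\[
\|e^{s|D|}N(v,v)\|_{H^2}\le C\|e^{s|D|}v\|_{H^3}^2 .
\]
Along the rays $t=t_0+se^{i\vartheta}$, $|\vartheta|\le\pi/4$, the quantity $Y=\|e^{s|D|}v\|^2_{H^3}$ therefore satisfies $Y'\le C(Y+Y^2)$ for all Galerkin approximations. This gives a holomorphic extension to a sector whose radius depends only on $\|v(t_0)\|_{H^3}$.
\end{proof}

\section{Linear deterministic theory}\label{sec:lin}

\subsection{Perturbations in anisotropic spaces}

\begin{proposition}[Stability]\label{prop:stab}
There is $c_0>0$, depending only on $h$, with the following property. For $v\in C([0,T];H)\cap L^2(0,T;H_+)$ there are $C,\eps_0>0$ such that, whenever $\|Z\|_\IF\le c_0$, the problem
\[
\partial_tr+Ar+F(v+Z,r)+F(r,v+Z)=f,\qquad r(0)=r_0,
\]
has a unique solution, and $\|r\|_{\IE_1}\le C(\|f\|_{\IE_0}+\|r_0\|_H)$. If $\|f\|_{\IE_0}+\|r_0\|_H\le\eps_0$, then the problem with $F(r,r)$ added on the left has a solution with the same bound. The same constants serve on all subintervals.
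\end{proposition}

\begin{proof}
Write $v=v'+v''$ with $v'=\IP v'$ smooth and $\|v''\|_\IF\le c_0$. The operator $F(v',\cdot)+F(\cdot,v')$ is bounded from $H_1$ to $H$. So the problem with $v'$ in place of $v+Z$ is uniquely solvable, and for $\lambda=\lambda(v')$ large the energy estimate gives
\[
\|e^{-\lambda t}r\|_{L^\infty H\cap L^2H_1}\le C_*\big(\|e^{-\lambda t}f\|_{\IE_0}+\|r_0\|_H\big)
\]
with an absolute constant $C_*$. By \eqref{eq:bil}, the remaining terms have weighted norm at most $4C_hc_0\|e^{-\lambda t}r\|_\IF$. A Neumann series proves the linear claim for small $c_0$, and the contraction principle the nonlinear one.
\end{proof}

In particular, solutions are unique, since the difference of two solutions solves the linear problem around their average. Moreover, the data $(v_0,g)$ admitting a solution on $[0,T]$ form an open set, on which the solution depends continuously.

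\subsection{Open flows}

Let $T\le1$. An \emph{open flow} is a field $v\in C^\infty([0,T]\times\overline\cD)^2$ with $\IP\cN(v)=0$ and $\partial_zv=0$ on $\Gamma_b$. Its \emph{stress} is $\partial_zv|_{\Gamma_u}$ and its \emph{leak} is $w(v)|_{\Gamma_u}=-h\dv_H\overline v$. An open flow without leak solves \eqref{eq:pe}--\eqref{eq:bc}.

For integers $s\ge0$ let $\IX^s$, with norm $|\cdot|_s$, consist of the fields in the parabolic Sobolev space $H^{s,s/2}((T-2,T)\times\cD)$ which vanish for $t<0$. It is an algebra for $s\ge3$. Consider the heat equation with right-hand side $f\in\IX^s$ and Neumann data $0$ on $\Gamma_b$ and $k|_{\Gamma_u}$ on $\Gamma_u$, where $k\in\IX^{s+1}$. It has a unique solution, and
\begin{equation}\label{eq:mr}
|\phi|_{s+2}\le C(|f|_s+|k|_{s+1})
\end{equation}
with $C$ independent of $T$, see \cite[Chapter 4]{LM}. If $f=\IP f$, then $\IP\phi$ solves the hydrostatic Stokes problem with the same data, because $\phi-\IP\phi$ is a $z$-independent gradient.

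For smooth $U$, smooth $\chi=\chi(x)\ge0$ and $\Lambda\ge0$, consider
\begin{equation}\label{eq:robin}
\IP\cL_U\phi=f,\quad \IP\phi=\phi,\quad \partial_z\phi=0\text{ on }\Gamma_b,\quad \partial_z\phi=-\Lambda\chi\phi\text{ on }\Gamma_u .
\end{equation}
Its energy identity reads $\frac12\frac d{dt}\|\phi\|_{L^2}^2+\mathfrak a(\phi)=\int_\cD f\cdot\phi$, where
\[
\mathfrak a(\phi)=\int_\cD\big(|\nabla\phi|^2+N(\phi,U)\cdot\phi\big)+\int_{\Gamma_u}\big(\Lambda\chi+\tfrac12w(U)\big)|\phi|^2 .
\]
Thus \eqref{eq:robin} is an injective compact perturbation of the Stokes problem. By the Fredholm alternative, it has a bounded solution operator $\IP\IX^s\to\IX^{s+2}$ for every $s$.

\begin{proposition}[Correction by feedback]\label{prop:corr}
Fix $\chi$ and $C_1>0$, and let $\delta>0$ be sufficiently small. Let $T\le1$ and $0\le\Lambda\le C_1/\delta$, and let $U$ be smooth with $\partial_zU=0$ on $\Gamma_b$. Assume that $\IP\cN(U)$ vanishes near $t=0$, that
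\[
\|U\|_{C^4([0,T]\times\overline\cD)}\le C_1\delta^{-5},\qquad |\IP\cN(U)|_3\le\delta^{60},
\]
and that at all times
\begin{equation}\label{eq:coer}
\mathfrak a(\phi)\ge-C_1T^{-1}\|\phi\|^2_{L^2}\qquad\text{for all }\phi=\IP\phi\in H^1(\cD)^2 .
\end{equation}
Then there is an open flow $U+r$ such that $r=\IP r$ vanishes near $t=0$, $\partial_zr=-\Lambda\chi r$ on $\Gamma_u$, and $\|r(T)\|_H\le\delta$.
\end{proposition}

\begin{proof}
Extend the coefficients to $t<0$ by Whitney's theorem. By \eqref{eq:coer}, the solution of \eqref{eq:robin} satisfies $|\phi|_0\le C|f|_0$. By \eqref{eq:mr} and interpolation,
\[
|\phi|_5\le C|f|_3+C\delta^{-5}|\phi|_5^{4/5}|\phi|_0^{1/5},\qquad\text{hence}\qquad|\phi|_5\le C\delta^{-25}|f|_3 .
\]
Since $|N(r,r')|_3\le C|r|_4|r'|_4$, the problem with $f=-\IP\cN(U)-\IP N(r,r)$ has a solution with $|r|_5\le C\delta^{35}$ by contraction. It vanishes on any initial interval on which $\IP\cN(U)$ does. Finally, $r\in\IX^{s+1}$ implies $N(r,r)\in\IX^s$ and so $r\in\IX^{s+2}$. Hence $r$ is smooth.
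\end{proof}

\subsection{The adjoint equation}

Let $\hat v$ be an unforced solution on $[0,T]$. The $L^2$-adjoint of the equation linearized at $\hat v$ is
\begin{equation}\label{eq:adj}
\partial_t\varphi+\Delta\varphi+\IP\Big[N(\hat v,\varphi)-\sum_{j=1,2}\varphi_j\nabla_H\hat v_j-\nabla_H\int_z^0\partial_z\hat v\cdot\varphi\,dz'\Big]=0 ,
\end{equation}
for $\varphi=\IP\varphi$ even on the doubled torus. Let $\|\cdot\|_*$ be the norm of $L^2_zH^{-2}_x$, which is dual to that of $H$ in the $L^2$-pairing.

\begin{proposition}[Observation at the surface]\label{prop:obs}
Let $\omega\subset\IT^2$ be nonempty and open, and let $m\in\mathbb N$. There are $c,C,\tau_0>0$ such that the following holds for every interval $[t_0,t_1]\subset[T/2,T]$ of length $\tau\le\tau_0$. There are $\chi,\tilde\chi\in C_c^\infty((t_0,t_1)\times\omega)$, with $\tilde\chi=1$ on $\supp\chi$ and with derivatives of order $j$ bounded by $C_j\tau^{-j}$, such that all smooth solutions of \eqref{eq:adj} satisfy
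\begin{align}
\|\varphi(t)\|_{C^5}&\le e^{C/\tau}\|\varphi(t_1)\|_*\qquad\text{whenever }\tilde\chi(t,\cdot)\ne0,\label{eq:up}\\
\|\varphi(t_0)\|_{L^2}&\le e^{C/\tau}\,\mathcal O(\varphi)^\theta\,\|\varphi(t_1)\|_*^{1-\theta},\qquad\theta=c/|\log\tau| .\label{eq:obs}
\end{align}
Here $\mathcal O(\varphi)=\|\chi\varphi|_{\Gamma_u}\|_{H^{-m}(\IR\times\IT^2)}+\|\chi\partial_z^2\varphi|_{\Gamma_u}\|_{H^{-m}(\IR\times\IT^2)}$.
\end{proposition}

\begin{proof}
The lower order terms in \eqref{eq:adj} form a first order operator composed of Fourier multipliers and multiplications by functions which are analytic by Lemma~\ref{lem:smooth}. Let $\varrho$ be small compared with their radius of analyticity. Along $t=t_1-se^{i\vartheta}$, $|\vartheta|\le\pi/4$, $0\le s\le\tau$, the quantity $Y=\|e^{(4\varrho s/\tau)|D|}\varphi\|^2_{H^{-2}}$ then satisfies $Y'\le C\tau^{-2}Y$. Let $t_*$ be the midpoint of $[t_0,t_1]$. It follows that $\varphi$ and its spatial derivatives up to order five are holomorphic and bounded by $M=e^{C/\tau}\|\varphi(t_1)\|_*$ for
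\[
|t-t_*|<\tau/8,\qquad|\operatorname{Im}(x,z)|<\varrho .
\]
Choose the cut-offs supported in $|t-t_*|<\tau/16$, with $\chi=1$ for $|t-t_*|<\tau/32$ and $x$ in a fixed disc about some $x_*\in\omega$. This gives \eqref{eq:up}.

Normalize $M=1$. Interpolating between $H^{-m}$ and $H^{m+4}$, we bound the traces of $\varphi$ and $\partial_z^2\varphi$ by $\tau^{-C}\mathcal O^{1/2}$ where $\chi=1$. The two-constants theorem, applied in each variable, bounds them by $\tau^{-C}\mathcal O^{c}$ on a complex polydisc of radius $c\tau$ about $(t_*,x_*)$. Also $\partial_z\varphi=0$ on $\Gamma_u$.

Applying $\partial_z$ to \eqref{eq:adj} removes both $\IP$ and the integral. The result is a differential system of order three, solved for $\partial_z^3\varphi$. After rescaling all variables by $\tau$, its coefficients are holomorphic and bounded uniformly in $\tau$. The linear Cauchy--Kovalevskaya theorem therefore gives $|\varphi|\le\tau^{-C}\mathcal O^c$ on a polydisc of radius $c'\tau$ about $(t_*,x_*,0)$.

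At $t=t_*$, Hadamard's three circles theorem extends this bound to a spatial polydisc of fixed radius, with exponent $c/|\log\tau|$. A fixed finite chain of such polydiscs covers the torus, so $\|\varphi(t_*)\|_{L^2}\le\tau^{-C}\mathcal O^\theta$. Finally, $\|\varphi(t_0)\|_{L^2}\le C\|\varphi(t_*)\|_{L^2}$ by the energy estimate.
\end{proof}

\section{Linear stochastic theory}\label{sec:stoch}

Let $\beta_k$ be independent Brownian motions and let $G_k$ be finitely or countably many fields with $\sum_k\|G_k\|^2_{H^3(\IT^2)}<\infty$. As in \cite{BHHS,Z}, the linear response to the boundary condition
\begin{equation}\label{eq:noise}
\partial_zV=\sum_kG_k\,\dot\beta_k\qquad\text{on }\Gamma_u
\end{equation}
is the stochastic convolution $Z(t)=\sum_k\int_0^te^{-(t-s)A}BG_k\,d\beta_k(s)$. For a deterministic stress $g$, put $Z_g(t)=\int_0^te^{-(t-s)A}Bg(s)\,ds$. Then $Z_g\in\IE_1$.

\begin{lemma}\label{lem:gauss}
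Almost surely $Z\in C([0,T];H_+)$. If $g=\sum_k\alpha_k(t)G_k$ is a finite sum with $\alpha_k\in L^2(0,T)$, then $Z$ lies with positive probability in each neighbourhood of $Z_g$ in this space.
\end{lemma}

\begin{proof}
One has $e^{-tA}BG=\IP[K_te^{t\Delta_H}G]$ with
\[
K_t(z)=\frac1h\sum_{j\in\mathbb Z}e^{-(j\pi/h)^2t}\cos(j\pi z/h).
\]
So $\|e^{-tA}BG\|_{H_+}\le C(1+t^{-1/4})\|G\|_{H^3}$, and the factorization method \cite[Chapter 5]{DZ} gives continuity. The law of $Z$ is a centred Gaussian measure. Its support contains its Cameron--Martin space \cite[Theorem 3.6.1]{B}, to which $Z_g$ belongs.
\end{proof}

\section{Global controllability}\label{sec:main}

\subsection{Notion of stochastic solution and main results}

A \emph{pathwise solution} of \eqref{eq:pe} with the stress \eqref{eq:noise} is $V=Z+u$, where $u\in\IE_1$ solves
\[
\partial_tu+Au+F(u+Z,u+Z)=0,\qquad u(0)=v_0\in H .
\]
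It is unique by Proposition~\ref{prop:stab}. It exists for a short time $T'$ by the same proposition, applied with $v=Z+e^{-tA}v_0$ and $f=-F(v,v)\mathbf 1_{(0,T')}$. It depends causally and continuously on $Z$, and so it is adapted.

In the following theorems, $\omega\subset\IT^2$ is any nonempty open set.

\begin{theorem}[Global exact controllability]\label{thm:exact}
Let $T>0$ and $v_0\in H$, and let $\hat v$ be an unforced solution on $[0,T]$. There is $g\in L^2(0,T;H^2(\IT^2))^2$, supported in $[0,T]\times\omega$, such that the solution of \eqref{eq:pe}--\eqref{eq:bc} exists on $[0,T]$ and $v(T)=\hat v(T)$.
\end{theorem}

\begin{theorem}[Nine wind profiles]\label{thm:nine}
There are $G_1,\dots,G_9\in C_c^\infty(\omega)^2$, depending only on $\omega$, with the following property. For all $T,\eps>0$ and $v_0,v_1\in H$ there are $\alpha_1,\dots,\alpha_9\in C_c^\infty(0,T)$ such that the solution with $g=\sum_{k=1}^9\alpha_k(t)G_k(x)$ exists on $[0,T]$ and $\|v(T)-v_1\|_H<\eps$.
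\end{theorem}

\begin{theorem}[Irreducibility]\label{thm:support}
Suppose that the profiles in \eqref{eq:noise} include those of Theorem~\ref{thm:nine}. Let $T,\eps>0$ and $v_0,v_1\in H$. With positive probability, the pathwise solution exists on $[0,T]$ and $\|V(T)-v_1\|_H<\eps$.
\end{theorem}

\begin{remark}
By \cite{LT}, unforced Leray--Hopf solutions with $L^2$-data belong to $H$ at all positive times. Waiting briefly before applying the control, one obtains Theorems~\ref{thm:exact} and~\ref{thm:nine} for these solutions as well. We treat the model of \cite{BHHS}; rotation, temperature and the size of the controls are not considered.
\end{remark}

For the proofs we replace $\omega$ by a small open square whose closure lies in the given set, and we centre it at the origin. A \emph{wind} is a stress in $L^2_tH^2_x$ with spatial support in $\overline\omega$.

\subsection{A streaming layer}

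Let $(X,\zeta)\in(\IR/2\pi\mathbb Z)^2\times(0,\infty)$, where $\zeta$ is a rescaled depth. Let $E^s$ consist of the fields $\Theta$ with $e^{\zeta/2}\Theta\in H^s$, and let $E^\infty=\bigcap_sE^s$. Writing $\langle\cdot\rangle$ for the mean in $X$, put
\begin{gather*}
I\Theta=\int_0^\infty\Theta\,d\zeta,\qquad I'\Theta=I\Theta-\langle I\Theta\rangle,\qquad W(\Theta)=\int_\zeta^\infty\dv_X\Theta\,d\zeta',\\
Q(\Theta,\Theta')=\Theta\cdot\nabla_X\Theta'+W(\Theta)\partial_\zeta\Theta' .
\end{gather*}
For $J=\sum_{k\ne0}J_ke^{ik\cdot X}$, the harmonic field $\mathcal HJ=\sum_{k}|k|J_ke^{ik\cdot X-|k|\zeta}$ satisfies $I\mathcal HJ=J$.

\begin{lemma}\label{lem:cell}
There are $C_0>0$ and a smooth map $(\sigma,\rho)\mapsto\Theta(\sigma,\rho)\in E^\infty$, defined near $0\in\IR^2$, with the following properties.
\begin{enumerate}
\item[(a)] $\Delta\Theta=Q(\Theta,\Theta)$, $\dv_XI\Theta=0$, and $|\nabla\Theta|\le C_0\max(|\sigma|,|\rho|)e^{-\zeta/2}$.
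\item[(b)] For $f\in E^\infty$, the problem $-\Delta\Theta'+Q(\Theta,\Theta')+Q(\Theta',\Theta)=f$, $I'\Theta'=0$, has a solution in $E^\infty$ which depends linearly and continuously on $f$ and smoothly on $(\sigma,\rho)$.
\item[(c)] $\langle I\Theta\rangle=\mu(\sigma,\rho)(1,-1)$, where $\mu(\sigma,0)=0$ and $\partial_\rho\mu(\sigma,0)\ne0$ for small $\sigma\ne0$.
\end{enumerate}
The same holds with $(1,1)$ in place of $(1,-1)$.
\end{lemma}

\begin{proof}
\emph{Step 1: Existence.} The problem $-\Delta\Theta=f$, $I'\Theta=0$ has a unique decaying solution $\cS f$, and $\cS\colon E^s\to E^{s+3/2}$ is bounded. Indeed, the mean in $X$ is found by integrating twice from $\zeta=\infty$. For the modes $k\ne0$, extend $f$ to $\zeta\in\IR$ and use
\[
\operatorname{Re}\big(|k|^2+(\xi+\tfrac i2)^2\big)\ge\tfrac34(|k|^2+\xi^2).
\]
This gives a particular solution $\Theta_p\in E^{s+2}$. Then $\cS f=\Theta_p-\mathcal HI'\Theta_p$, and $\mathcal H$ maps $H^{s+2}$ into $E^{s+3/2}$. Hence $\cS Q$ maps $E^s\times E^s$ into $E^{s+1/2}$ for $s\ge3$.

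Let $k_1=(1,0)$, $k_2=(0,1)$, $k_3=(-1,-1)$, $\kappa_j=|k_j|$ and $(\alpha_1,\alpha_2,\alpha_3)=(\sigma,\sigma,\rho)$. The field
\[
\Theta^{(1)}=\sum_{j=1}^3\alpha_jk_j^\perp\cos(k_j\cdot X)e^{-\kappa_j\zeta}
\]
is harmonic and $\dv_X\Theta^{(1)}=0$. Let $\Theta$ be the unique small solution in $E^3$ of $\Theta=\Theta^{(1)}-\cS Q(\Theta,\Theta)$. It lies in $E^\infty$ by the gain of half a derivative. The operator $\mathcal K=\cS Q(\Theta,\cdot)+\cS Q(\cdot,\Theta)$ is small on $E^3$ and has the same gain, so $1+\mathcal K$ is invertible on every $E^s$, $s\ge3$. The implicit function theorem gives smooth dependence. This proves (a), and (b) holds with $\Theta'=(1+\mathcal K)^{-1}\cS f$.

\emph{Step 2: Symmetries.} Let $R$ be orthogonal with $R\mathbb Z^2=\mathbb Z^2$. The map $\Theta\mapsto R^{-1}\Theta(RX+X_0,\zeta)$ commutes with $\cS$ and $Q$. For $RX=(-X_2,-X_1)$ and $X_0=0$ it fixes $\Theta^{(1)}$, so $\langle I\Theta\rangle$ is parallel to $(1,-1)$. For $R=-\mathrm{Id}$ and $X_0=(\pi,\pi)$ it replaces $\rho$ by $-\rho$, so $\mu$ is odd in $\rho$. The choice $R=\operatorname{diag}(1,-1)$ yields the family with direction $(1,1)$.

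\emph{Step 3: The flux.} Averaging the equation gives $\partial_\zeta\langle\Theta\rangle=\langle W(\Theta)\Theta\rangle$. Since $W(\Theta^{(1)})=0$,
\[
\langle I\Theta\rangle=-\int_0^\infty\zeta\,\langle W^{(2)}\Theta^{(1)}\rangle\,d\zeta+O(|(\sigma,\rho)|^4),
\]
where $W^{(2)}$ is the quadratic part of $W(\Theta)$. It vanishes at $\zeta=0$ and solves $\Delta W^{(2)}=W(\Theta^{(1)}\cdot\nabla_X\Theta^{(1)})$. We compute
\[
\dv_X(\Theta^{(1)}\cdot\nabla_X\Theta^{(1)})=-2\sum_{i<j}\alpha_i\alpha_j\sin(k_i\cdot X)\sin(k_j\cdot X)e^{-(\kappa_i+\kappa_j)\zeta}.
\]
Let $\{i,j,l\}=\{1,2,3\}$. Then $k_i+k_j=-k_l$, while $k_i-k_j$ is none of $\pm k_1,\pm k_2,\pm k_3$. With $L=2+\sqrt2$ and $s_l=L-\kappa_l$, the part of $W^{(2)}$ with frequencies $\pm k_l$ is therefore
\[
\alpha_i\alpha_j\cos(k_l\cdot X)\,\frac{e^{-s_l\zeta}-e^{-\kappa_l\zeta}}{s_l(s_l^2-\kappa_l^2)} .
\]
Using $\int_0^\infty\zeta e^{-a\zeta}d\zeta=a^{-2}$, we find that the cubic part of $\langle I\Theta\rangle$ equals
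\[
\frac{\sigma^2\rho}{8L^3}\sum_{l=1}^3\gamma(\kappa_l)k_l^\perp=\frac{\sigma^2\rho}{8L^3}\big(\gamma(\sqrt2)-\gamma(1)\big)(1,-1),\qquad\gamma(\kappa)=\frac{L+2\kappa}{\kappa^2(L-\kappa)} .
\]
As $\gamma(1)=3\sqrt2-2$ and $\gamma(\sqrt2)=(2+3\sqrt2)/4$ differ, (c) follows.
\end{proof}

\subsection{Sealing the surface}

\begin{proposition}\label{prop:seal}
Let $v$ be an open flow on $[0,T]$ whose stress is a wind and whose leak is $\dv_H\Psi$ with $\Psi\in C_c^\infty((0,T)\times\omega)^2$. For every $\eps>0$ there is a smooth solution $\tilde v$ of \eqref{eq:pe}--\eqref{eq:bc}, driven by a wind, with $\tilde v(0)=v(0)$ and $\|\tilde v(T)-v(T)\|_H<\eps$.
\end{proposition}

\begin{proof}
Fix $\sigma_0>0$ so small that $32C_0\sigma_0\le1$ and that Lemma~\ref{lem:cell} applies for $|\sigma|,|\rho|\le\sigma_0$. The map $\rho\mapsto\mu(\sigma_0,\rho)$ has a smooth local inverse on some interval $[-\mu_0,\mu_0]$, with values in $[-\sigma_0,\sigma_0]$. These constants are absolute.

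Write $\Psi$ as a finite sum of fields $\Psi_0=\psi_0\,(1,\pm1)$ with $\psi_0\in C_c^\infty((0,T)\times\omega)$ and $|\psi_0|\le\mu_0$. By finite induction it suffices to prove the following. For \emph{any} open flow $v$ driven by a wind there is another one, driven by a wind, with the same initial value, with leak diminished by $\dv_H\Psi_0$, and with final value arbitrarily close to $v(T)$.

\emph{Step 1: The ansatz.} Choose $\sigma\in C_c^\infty((0,T)\times\omega)$ with $0\le\sigma\le\sigma_0$ and $\sigma=\sigma_0$ on $\supp\psi_0$. Define $\rho(t,x)$ by $\mu(\sigma_0,\rho)=\psi_0$, and let $\Theta_0(t,x)=\Theta(\sigma,\rho)$. Then $\Theta_0$ vanishes outside $K=\supp\sigma$, and
\[
\langle I\Theta_0\rangle=\Psi_0,\qquad I'\Theta_0=\nabla_X^\perp\psi\quad\text{with }\langle\psi\rangle=0 .
\]
Let $1/\delta\in2\pi\mathbb N$. For a profile $\Theta(t,x,X,\zeta)$ write $[\Theta]=\Theta(t,x,x/\delta,-z/\delta)$. For a smooth field $v'$ one has, up to terms exponentially small in $1/\delta$,
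\begin{equation}\label{eq:two}
\cN(v'+\delta^{-1}[\Theta])=\cN(v')+\delta^{-3}\big[Q(\Theta,\Theta)-\Delta_{X,\zeta}\Theta+\delta\cR(v',\Theta)\big].
\end{equation}
Here, with $W_x(\Theta)=\int_\zeta^\infty\dv_x\Theta\,d\zeta'$,
\begin{align*}
\cR={}&\Theta\cdot\nabla_x\Theta+W_x(\Theta)\partial_\zeta\Theta-2(\nabla_x\cdot\nabla_X)\Theta+v'\cdot\nabla_X\Theta-w(v')\partial_\zeta\Theta\\
&+\delta\big(\partial_t\Theta-\Delta_x\Theta+v'\cdot\nabla_x\Theta+\Theta\cdot\nabla_Hv'-(W(\Theta)+\delta W_x(\Theta))\partial_zv'\big).
\end{align*}
The functions $v'$, $\nabla v'$ and $w(v')$ are extended below $z=-h$ by a fixed smooth extension operator and evaluated at $z=-\delta\zeta$. They are then multipliers on every $E^s$, uniformly in $\delta$.

\emph{Step 2: Expansion to all orders.} For fields, $O(\delta^j)$ refers to all $C^k$-norms. For profiles, it refers to all $(t,x)$-derivatives in all $E^s$. We construct $v^j=v+O(\delta)$ and $\Theta^j=\Theta_0+O(\delta)$ such that $\Theta^j=0$ outside $K$, $v^j=v$ near $t=0$, $\partial_zv^j=\partial_zv$ on $\Gamma_u\cup\Gamma_b$, and
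\begin{gather}
\IP\cN(v^j)=O(\delta^{j+1}),\qquad f^j:=Q(\Theta^j,\Theta^j)-\Delta_{X,\zeta}\Theta^j+\delta\cR(v^j,\Theta^j)=O(\delta^{j+1}),\label{eq:res}\\
I'\Theta^j=\nabla_X^\perp\psi+\delta\nabla_x^\perp\psi,\qquad\dv_H\big(h\overline{v^j}+\langle I\Theta^j\rangle\big)=\dv_H(h\overline v+\Psi_0).\label{eq:flux}
\end{gather}
Start with $v^0=v$ and $\Theta^0=\Theta_0+\delta\mathcal H\nabla_x^\perp\psi$. Given step $j$, let $\Theta'$ be the solution from Lemma~\ref{lem:cell}(b) at $\Theta_0$ with right-hand side $-f^j$. Let $y=-h^{-1}\langle I\Theta'\rangle+\phi$, where $\phi$ solves \eqref{eq:robin} with $U=v$, $\Lambda=0$ and right-hand side chosen so that $\IP\cL_vy=-\IP\cN(v^j)$. Both $\Theta'$ and $y$ are $O(\delta^{j+1})$.

Put $\Theta^{j+1}=\Theta^j+\Theta'$ and $v^{j+1}=v^j+y$. This preserves \eqref{eq:flux}. Every term left in \eqref{eq:res} contains $\Theta'$ or $y$ and a further factor $O(\delta)$, which completes the induction.

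Fix $j=70$ and let $u=\delta^{-1}[\Theta^j]$. Let $\eta(z)\in[0,1]$ be a cut-off which equals $1$ for $z\ge-h/4$ and $0$ for $z\le-h/2$, and set
\[
U=v^j+\eta u+\frac1h\int_{-\infty}^0(1-\eta)u\,dz .
\]
Then $h\overline U=h\overline{v^j}+\langle I\Theta^j\rangle+\delta\nabla_H^\perp[\psi]$. By \eqref{eq:flux}, $U$ has exactly the required leak. Its stress is a wind, $U=v$ near $t=0$, and $U(T)=v(T)+O(\delta)$. The cut-off causes only exponentially small errors, and each derivative costs at most a factor $\delta^{-1}$. So \eqref{eq:two} and \eqref{eq:res} give the size conditions of Proposition~\ref{prop:corr}.

\emph{Step 3: Coercivity.} Take $\chi\in C_c^\infty(\omega)$, $0\le\chi\le1$, equal to $1$ on the spatial projection of $K$, and $\Lambda=1/\delta$. For small $\delta$,
\[
|\nabla U|\le C+2C_0\sigma_0\,\delta^{-2}e^{z/2\delta}\chi .
\]
Let $\phi=\IP\phi$. Since $w(\phi)=0$ on $\Gamma_u$,
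\[
|\phi(x,z)|^2+|w(\phi)(x,z)|^2\le2|\phi(x,0)|^2+2|z|\int_{-h}^0|\nabla\phi|^2dz' .
\]
Hence the singular part of $\nabla U$ contributes to $\int|N(\phi,U)\cdot\phi|$ at most
\[
2C_0\sigma_0\Big(4\delta^{-1}\int_{\Gamma_u}\chi|\phi|^2+8\int_\cD|\nabla\phi|^2\Big)\le\Lambda\int_{\Gamma_u}\chi|\phi|^2+\frac12\int_\cD|\nabla\phi|^2 .
\]
The bounded part of $\nabla U$ and the leak, which does not depend on $\delta$, are absorbed by Young's inequality and the trace inequality. So \eqref{eq:coer} holds uniformly in $\delta$, and Proposition~\ref{prop:corr} yields the desired open flow.
\end{proof}

\subsection{Approximate controllability}

For $v_0,v_1\in H$ we write $v_0\rightsquigarrow v_1$ if, for every $\eps>0$, some wind steers $v_0$ to within $\eps$ of $v_1$ in a time less than $\eps$. This relation is closed in $v_1$, and it is transitive by Proposition~\ref{prop:stab}.

\begin{lemma}[Impulses below the patch]\label{lem:jump}
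Let $v_0\in H$, and let $\phi\in C^\infty(\overline\cD)^2$ vanish for $x$ outside a compact subset of $\omega$. Then $v_0\rightsquigarrow v_0+\IP\phi$.
\end{lemma}

\begin{proof}
By density we may assume that $\phi\in C_c^\infty(\omega\times(-h+d,0))^2$ for some $d>0$. After a short unforced evolution, we may also assume by Lemma~\ref{lem:smooth} that the unforced solution $v^f$ with datum $v_0$ is smooth on the doubled torus up to $t=0$.

Choose $q\in C_c^\infty(\omega)$ equal to $-|x|^2/2$ on a concentric square containing the horizontal support of $\phi$. Choose $0\le\lambda\in C_c^\infty(0,1)$ with $e^{2\lambda}d>h$ on $[\frac13,\frac23]$, and put $a(s,x)=\lambda'(s)\nabla_Hq$. Let $\Phi_s$ be the flow of $a$. The flow of $(a,w(a))$ on $\IT^2\times[-h,\infty)$ is
\[
\Xi_s(x,z)=\Big(\Phi_s(x),\,-h+\frac{z+h}{\det D\Phi_s(x)}\Big).
\]
It satisfies $\Xi_1=\mathrm{id}$, and for $s\in[\frac13,\frac23]$ it lifts $\supp\phi$ above the surface.

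On $[0,\delta]$ we try $U(t)=v^f(t)+\delta^{-1}a(s)+u(s)$, where $s=t/\delta$ and $u=\IP u$. Put $\cT u=\partial_su+N(a,u)+N(u,a)$. Since $a$ is a gradient, $\delta\,\IP\cN(U)$ equals
\[
R(u)=\IP\big[\cT u+N(a,v^f)+N(v^f,a)+\delta\big(N(v^f,u)+N(u,v^f)+N(u,u)-\Delta u\big)\big].
\]
Moreover,
\begin{equation}\label{eq:form}
\partial_s\big(D\Phi_s^{\mathsf T}\,u\circ\Xi_s\big)=D\Phi_s^{\mathsf T}\,(\cT u)\circ\Xi_s,\qquad\IP\cT\IP=\IP\cT .
\end{equation}
The second identity holds because $\cT\nabla_Hp=\nabla_H(\partial_sp+a\cdot\nabla_Hp)$ for $p=p(s,x)$.

Let $b(s)$ be smooth with $b=0$ for $s\le\frac13$ and $b=1$ for $s\ge\frac23$. Extend $\phi$ by zero and define $\tilde u$ by $D\Phi_s^{\mathsf T}\,\tilde u\circ\Xi_s=v_0+b(s)\phi$. By \eqref{eq:form}, $\cT\tilde u=0$ in $\cD$. Thus $u^0=\IP\tilde u-v_0$ satisfies $R(u^0)=O(\delta)$ and $u^0(1)=\IP\phi$.

Let $\mathcal E$ be the class of smooth fields which vanish near $s=0$ and whose $z$-derivatives of odd order vanish on $\Gamma_b$ and on $(\IT^2\setminus\supp q)\times\{0\}$. It contains $u^0$. By parity, it contains $R(u)$ whenever it contains $u=\IP u$. For $f\in\mathcal E$, extend $f$ above the surface and integrate \eqref{eq:form} to solve $\cT y=f$, $y(0)=0$. Then $y\in\mathcal E$, because $\Xi_s$ acts linearly on $z+h$ and $\cT=\partial_s$ outside $\supp q$.

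We can therefore define $u^{j+1}=u^j+\IP y$ with $\cT y=-R(u^j)$. Inductively, $R(u^j)=O(\delta^{j+1})$ with all $(s,x,z)$-derivatives. For $u=u^{70}$, the size conditions of Proposition~\ref{prop:corr} hold with $T=\delta$.

Here $\nabla_HU=O(1/\delta)$ and $\partial_zU=O(1)$. The leak is $\dv_H(-ha/\delta)$, and the stress is supported in $\supp q$. So \eqref{eq:coer} holds with $0\le\chi\in C_c^\infty(\omega)$ equal to $1$ on $\supp q$ and $\Lambda=C/\delta$. We obtain an open flow on $[0,\delta]$ from $v_0$ to $v_0+\IP\phi+O(\delta)$, and Proposition~\ref{prop:seal} applies to it.
\end{proof}

Call a smooth field \emph{localized} if it vanishes for $x$ outside a compact subset of $\omega$.

\begin{lemma}[Localized forces]\label{lem:force}
Let $v\in\IE_1$ solve $\partial_tv+Av+F(v,v)=\IP f$ on $[0,T]$ with $f$ localized. For every $\eps>0$, some wind steers $v(0)$ to within $\eps$ of $v(T)$ in a time less than $T+\eps$.
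\end{lemma}

\begin{proof}
Let $t_j=jT/n$ and $Z_n(t)=-\int_{t_j}^t\IP f\,ds$ for $t_j\le t<t_{j+1}$. Then $Z_n\to0$ in $L^\infty_tH_1$. Apply the nonlinear part of Proposition~\ref{prop:stab} with right-hand side $-AZ_n-F(v+Z_n,v+Z_n)+F(v,v)$. This gives $r_n\to0$ in $\IE_1$ such that $v+Z_n+r_n$ is unforced between the times $t_j$, where it jumps by projections of localized fields. For fixed large $n$, replace each of the finitely many jumps by a short passage from Lemma~\ref{lem:jump} and use continuous dependence.
\end{proof}

\begin{proposition}\label{prop:approx}
One has $v_0\rightsquigarrow v_1$ for all $v_0,v_1\in H$.
\end{proposition}

\begin{proof}
We may assume that $v_0$ and $v_1$ are smooth, and we use the return method \cite{C,CF}. The fields in $\mathfrak A=\IP C_c^\infty(\omega)^2$ are independent of $z$ and divergence free, and their curl is localized.

Their values span $\IR^2$ at every point $x_0$. This is clear if $x_0\in\omega$. Otherwise, let $\xi$ be orthogonal to these values, and let $\mathsf G$ be the Green function of $\Delta_H$. Then $\nabla_H(\xi\cdot\nabla_H\mathsf G)(\cdot-x_0)$ vanishes on $\omega$, and by analyticity on $\IT^2\setminus\{x_0\}$. The singularity at $x_0$ forces $\xi=0$.

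The orbits of the group generated by the flows of $\mathfrak A$ are therefore open, so there is only one. By compactness, finitely many excursions, each followed by its reverse, give a field $a=\sum_i\alpha_i(s)a_i(x)$ with $a_i\in\mathfrak A$ and $\alpha_i\in C_c^\infty(0,1)$ whose flow satisfies $\Phi_1=\mathrm{id}$ and carries every point through $\omega$. Choose $0\le\eta\in C_c^\infty(\omega)$ such that
\[
b(s,x)=\int_0^s\eta(\Phi_{s'}(x))\,ds'\Big/\int_0^1\eta(\Phi_{s'}(x))\,ds'
\]
is defined for all $x$. Let $u=\IP\tilde u$, where
\[
D\Phi_s(x)^{\mathsf T}\,\tilde u(s,\Phi_s(x),z)=v_0(x,z)+b(s,x)(v_1-v_0)(x,z).
\]
Then $u(0)=v_0$ and $u(1)=v_1$. Moreover, $\partial_su+a\cdot\nabla_Hu+(Da)^{\mathsf T}u$ is localized up to a $z$-independent gradient. Also $u\cdot\nabla_Ha-(Da)^{\mathsf T}u=(\curl a)u^\perp$ and $\IP(a\cdot\nabla_Ha)=\IP((\curl a)a^\perp)$. Hence $U(t)=\delta^{-1}a(t/\delta)+u(t/\delta)$ solves on $[0,\delta]$
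\[
\partial_tU+AU+F(U,U)=\IP f+R,\qquad R=\big(Au+F(u,u)\big)(t/\delta),
\]
with $f$ localized and $\|R\|_{\IE_0}\le C\sqrt\delta$.

Since $w(a)=0$ and $\partial_za=0$, horizontal integration by parts gives
\[
|\langle F(U,r)+F(r,U),r\rangle|\le C\delta^{-1}\|r\|_H^2+C\|r\|_{H_1}\|r\|_H .
\]
So the solution operator of the linearization at $U$ is bounded from $\IE_0$ to $\IF$ on $[0,\delta]$, uniformly in $\delta$. By \eqref{eq:bil} and contraction, $R$ is removed by a correction of size $O(\sqrt\delta)$. Lemma~\ref{lem:force} completes the proof.
\end{proof}

\subsection{Exact controllability}

Let $\hat v$, $[t_0,t_1]$, $\tau$, $\chi$ and $\tilde\chi$ be as in Proposition~\ref{prop:obs}. Put $Ly=\partial_ty+Ay+F(\hat v,y)+F(y,\hat v)$.

\begin{lemma}[Quadratic interaction]\label{lem:quad}
If $m$ is large enough, the following holds. Let $\|\Psi\|_{H^m(\IR\times\IT^2)}\le a^2$ with $a>0$, and let $n\in2\pi\mathbb N$. There is $y=\IP y$, vanishing for $(t,x)\notin\supp\tilde\chi$, such that
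\[
\|y\|_{C^4}\le\tau^{-C}n^6a,\qquad\|Ly-B(\partial_zy|_{\Gamma_u})\|_{\IE_0}\le\tau^{-C}n^{-200}a ,
\]
and such that, for all smooth $\varphi$ with $\partial_z\varphi=0$ on $\Gamma_u$,
\begin{multline}\label{eq:quad}
\Big|\int\!\!\int_\cD\big(y\otimes y:\nabla_H(\varphi-\varphi|_{\Gamma_u})+w(y)y\cdot\partial_z\varphi\big)-\int\!\!\int_{\Gamma_u}\chi\Psi\cdot\partial_z^2\varphi\Big|\\
\le\tau^{-C}n^{-1/2}a^2\sup_{\tilde\chi(t,\cdot)\ne0}\|\varphi(t)\|_{C^5}.
\end{multline}
\end{lemma}

\begin{proof}
Only finitely many derivatives of $\Psi$ will occur, and this determines $m$. The symbol $O(\cdot)$ includes the necessary derivatives of amplitudes and allows factors $\tau^{-C}$. First let $\Psi=\psi e_2$, and set
\[
\alpha=\tfrac83n^{3/4}a^{-1}\chi\psi,\quad\beta=n^{5/4}a\tilde\chi,\qquad\alpha_0=n^{3/4}a,\quad\beta_0=n^{5/4}a .
\]
We start from the two fields
\[
y^\alpha=n^{-1}\nabla_H(\alpha e^{inx_1})\big(e^{nz}-\overline{e^{nz}}\big),\qquad y^\beta=n^{-1}\nabla_H^\perp(\beta e^{inx_1})\,e^{nz},
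\]
where the bar is the vertical mean. Both satisfy the constraint.

\emph{Step 1: Correctors.} A \emph{layer} is a field $e^{inx_1}\ell(t,x,-nz)$ whose amplitude $\ell(t,x,\zeta)$ decays like $e^{-\zeta/2}$. A \emph{bulk term} is a field $e^{inx_1}b(t,x,z)$ whose odd $z$-derivatives vanish on $\Gamma_b$. A field has \emph{order} $\nu$ if it is a layer $O(\nu)$ plus a bulk term $O(\nu/n)$. For layers we integrate from $z=-\infty$ in the definition of $w$, at the price of an exponentially small error. Then $\cL_{\hat v}$ acts on layer amplitudes as $n^2(1-\partial_\zeta^2)+O(n)$ and on bulk amplitudes as $n^2+O(n)$.

Given a residual of order $n^2\nu$, invert these leading parts, using the kernel $\frac12e^{-|\zeta-\zeta'|}$ for the layer. Add a multiple $c(t,x)\in\mathbb C^2$ of $e^{inx_1+nz}$ to make the vertical mean zero. This correction has order $\nu$ and leaves a residual of order $n\nu$. If the residual is a layer, so is the correction.

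Up to a $z$-independent gradient, $\cL_{\hat v}y^\alpha$ has order $n\alpha_0$, and $\cL_{\hat v}y^\beta$ is a layer $O(n\beta_0)$. After finitely many corrections the residuals are as small as required. The stress on $\Gamma_b$ is exponentially small and is counted as part of the residual in $\IE_0$. In total, $y^\alpha$ is changed by a field of order $\alpha_0/n$, and $y^\beta$ by a layer $O(\beta_0/n)$. With the corrected fields, put $y=\operatorname{Re}y^\alpha+\operatorname{Im}y^\beta$.

\emph{Step 2: The interaction.} We have
\begin{align*}
y&=-\alpha\sin(nx_1)\big(e^{nz}-\tfrac1{nh}\big)e_1+\beta\cos(nx_1)e^{nz}e_2+O(\beta_0n^{-1}e^{nz/2}+\alpha_0n^{-2}),\\
w(y)&=-\alpha\cos(nx_1)\big(1-e^{nz}+\tfrac zh\big)+O(\beta_0n^{-1}e^{nz/2}+\alpha_0n^{-1}).
\end{align*}
In the integral over $\cD$ in \eqref{eq:quad}, the terms with phase $e^{\pm2inx_1}$ are $O(\beta_0^2n^{-3})$ after three integrations by parts in $x_1$. They include the product of the leading term of $w(y)$ with the leading $e_1$-component of $y$.

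For the other terms we use
\[
\nabla_H(\varphi-\varphi|_{\Gamma_u})=O(z^2),\qquad\partial_z\varphi=z\,\partial_z^2\varphi|_{\Gamma_u}+O(z^2),
\]
and $\int_{-h}^0|z|^je^{nz/2}dz\le Cn^{-j-1}$. Up to $O(\beta_0^2n^{-3}+\alpha_0^2n^{-2})=O(n^{-1/2}a^2)$, their vertical integral equals
\[
-\frac{\alpha\beta}2\int_{-\infty}^0z(1-e^{nz})e^{nz}dz\;\partial_z^2\varphi_2|_{\Gamma_u}=\frac{3\alpha\beta}{8n^2}\,\partial_z^2\varphi_2|_{\Gamma_u}=\chi\psi\,\partial_z^2\varphi_2|_{\Gamma_u}.
\]
For general $\Psi$, add the field obtained by exchanging the two horizontal directions. The mixed products have phases $e^{in(\pm x_1\pm x_2)}$ and are again $O(\beta_0^2n^{-3})$.
\end{proof}

\begin{proposition}[Local exact controllability]\label{prop:local}
Let $\hat v$ be unforced on $[0,T]$. There are arbitrarily small $T_*>0$ such that every state sufficiently close in $H$ to $\hat v(T-T_*)$ is steered by a wind to $\hat v(T)$ in time $T_*$.
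\end{proposition}

\begin{proof}
Let $\kappa=10^{-3}$. We first consider one interval $[t_0,t_1]$ of sufficiently small length $\tau$ and the initial value $\hat v(t_0)+y_0$, where
\[
\|y_0\|_H\le\eps\le\exp(-\tau^{-2}).
\]
All factors $e^{C/\tau}$ and $\tau^{-C}$ are then at most $\eps^{-\kappa\theta/2}$.

Distinguishing whether $\mathcal O(\varphi)\le\eps^\kappa\|\varphi(t_1)\|_*$ or not, we deduce from \eqref{eq:obs} that
\[
\Big|\int_\cD y_0\cdot\varphi(t_0)\Big|\le\eps^{1-2\kappa}\mathcal O(\varphi)+\eps^{1+\kappa\theta/2}\|\varphi(t_1)\|_* .
\]
By the Hahn--Banach theorem there are $g_0$ and $\Psi$ of $H^m$-norm at most $\eps^{1-2\kappa}$ such that, for all smooth solutions of \eqref{eq:adj},
\begin{equation}\label{eq:hb}
\Big|\int_\cD y_0\cdot\varphi(t_0)+\int\!\!\int_{\Gamma_u}\chi\,(g_0\cdot\varphi+\Psi\cdot\partial_z^2\varphi)\Big|\le\eps^{1+\kappa\theta/2}\|\varphi(t_1)\|_* .
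\end{equation}
Take $y$ from Lemma~\ref{lem:quad} with $a=\eps^{1/2-\kappa}$ and $n$ comparable to $\eps^{-8\kappa}$. Let
\[
g_1=\chi g_0+\dv_H\int_{-h}^0y\otimes y\,dz,
\]
and solve $Lu=Bg_1-F(y,y)$, $u(t_0)=y_0$. Test this equation with $\varphi$. By \eqref{eq:quad}, \eqref{eq:up} and \eqref{eq:hb},
\[
\|u(t_1)\|_H\le\eps^{1+\kappa\theta/2}+\eps^{1+\kappa}.
\]
Moreover $\|y\|_{\IE_1}\le\tau^{-C}n^6a$ and $\|u\|_{\IE_1}\le\tau^{-C}n^{12}a^2$.

The field $\hat v+y+u$ solves the equation with the wind $g=g_1+\partial_zy|_{\Gamma_u}$, up to $F(y,u)+F(u,y)+F(u,u)$ and the residual of $y$. In $\IE_0$ these errors are at most $\tau^{-C}(n^{18}a^3+n^{-200}a)\le\eps^{5/4}$. Proposition~\ref{prop:stab} removes them. Since $y(t_0)=y(t_1)=0$, the exact solution $v$ satisfies
\begin{equation}\label{eq:step}
\|g\|_{L^2_tH^2_x}+\|v-\hat v\|_{\IE_1}\le\eps^{1/3},\qquad\|v(t_1)-\hat v(t_1)\|_H\le\eps^{1+\kappa\theta/4}.
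\end{equation}

Now let $j_0$ be large and $T_*=\sum_{j\ge j_0}j^{-2}$. Divide $[T-T_*,T)$ into consecutive intervals of lengths $j^{-2}$, with exponents $\theta_j=c/(2\log j)$. Put $\eps_{j_0}=\exp(-j_0^4)$ and $\eps_{j+1}=\eps_j^{1+\kappa\theta_j/4}$. Since $(1+1/j)^4\le1+\kappa\theta_j/4$, we have $\eps_j\le\exp(-j^4)$ for all $j\ge j_0$. If the initial distance is at most $\eps_{j_0}$, then \eqref{eq:step} applies successively on all these intervals. The bounds are summable, so $g\in L^2_tH^2_x$, $v\in\IE_1$ and $v(T)=\hat v(T)$.
\end{proof}

\subsection{Reduction to nine profiles}

Fix $v_0\in H$ and $T>0$. Let $\mathcal G\subset L^2(0,T;H^2(\IT^2))^2$ be the open set of stresses for which the solution exists on $[0,T]$, and let $S(g)=v(T)$. For a finite-dimensional space $E\subset C^\infty(\IT^2)^2$, let $\mathsf R(E)$ be the closure in $H$ of $S(\mathcal G\cap L^2(0,T;E))$. Let $\mathsf C(E)$ be the closure in $H^2$ of the cone of finite sums
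\[
G_0-\sum_i\dv_H(G_i\otimes G_i),\qquad G_0,G_i\in E .
\]

\begin{lemma}[Oscillating winds]\label{lem:relax}
If $G'$ is smooth and $\pm G'\in\mathsf C(E)$, then $\mathsf R(E+\IR G')=\mathsf R(E)$.
\end{lemma}

\begin{proof}
Let $g\in\mathcal G$ have the solution $v$, and let $G\in E$ and $\alpha\in C_c^\infty(0,T)$. We claim that $S(g)$ is a limit of states
\begin{equation}\label{eq:claim}
S\big(g+\alpha^2\dv_H(G\otimes G)+\lambda_n(t)G\big),\qquad\lambda_n\in C_c^\infty(0,T).
\end{equation}
Splitting $\alpha^2$ into equal parts and iterating, we may assume that $\|\alpha\|_\infty\|G\|_{H^3}$ is small in terms of $c_0$. This uses that $c_0$ does not depend on $v$.

The functions
\[
q_n=2\sqrt n\,e^{nz}\cos(2n^2t+nz),\qquad\tilde q_n=-\operatorname{Re}\frac{e^{4in^2t+\sqrt2(1+i)nz}}{2\sqrt2\,in}
\]
solve the heat equation in $(t,z)$, and
\begin{equation}\label{eq:stokes}
\int_{-\infty}^0q_n^2\,dz+\partial_z\tilde q_n(t,0)=1 .
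\end{equation}
Put $Z_n=\IP[\alpha Gq_n+\alpha^2\dv_H(G\otimes G)\tilde q_n]$ and $\lambda_n=\alpha\,\partial_zq_n(t,0)$. Then $\|Z_n\|_\IF\le c_0$ for large $n$. The $L^1_z$-norms of $q_n$ and $z\partial_zq_n$ are $O(n^{-1/2})$, and those of $\tilde q_n$ and $z\partial_z\tilde q_n$ are smaller.

Since $L^1_zH^2_x$ acts boundedly on $H_1$, we obtain in $\IE_0$
\begin{align*}
\partial_tZ_n+AZ_n&=B\big(\lambda_nG+\alpha^2\dv_H(G\otimes G)\,\partial_z\tilde q_n(t,0)\big)+o(1),\\
F(Z_n,Z_n)&=B\Big(\alpha^2\dv_H(G\otimes G)\int_{-\infty}^0q_n^2\,dz\Big)+o(1).
\end{align*}
The second line uses $w(Z_n)=O(n^{-1/2})$ and $\|\phi(\cdot,z)-\phi(\cdot,0)\|_{H^2}\le|z|^{1/2}\|\phi\|_{H_1}$.

Furthermore $F(v,Z_n)+F(Z_n,v)\to0$ in $\IE_0$. For smooth $v$ this follows from the $L^1_z$-bounds and $w(v)=O(|z|)$, and in general from density and \eqref{eq:bil}. By \eqref{eq:stokes}, $v+Z_n$ solves the equation with the stress in \eqref{eq:claim} up to $o(1)$. As $Z_n(0)=Z_n(T)=0$, Proposition~\ref{prop:stab} proves the claim.

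Differences of squares of functions in $C_c^\infty(0,T)$ are dense in $L^2(0,T)$. So every stress with values in $E+\IR G'$ is a limit of stresses $g_0-\sum_i\alpha_i^2\dv_H(G_i\otimes G_i)$ with $g_0\in L^2(0,T;E)$ and $G_i\in E$. Use the continuity of $S$ on $\mathcal G$ and apply the claim to each term.
\end{proof}

Let $f\in C^\infty(\IT^2)$ be positive on the square $\omega$ and zero elsewhere. Let $\eta$ be a cut-off equal to $1$ near $\overline\omega$ and supported in a slightly larger square inside the originally given set. Put
\[
a_1=\eta e_1,\qquad a_2=\eta\,(x_1^3+x_1x_2)e_1,\qquad a_3=\eta\,(2+x_1)e_2 .
\]
The nine profiles are
\begin{equation}\label{eq:nine}
a_i,\quad\dv_H(a_i\otimes a_i)\quad(i=1,2,3),\qquad fe_1,\quad fe_2,\quad x_2fe_1 .
\end{equation}
Let $E_0$ be their span. Call a field \emph{available} if it lies in a space obtained from $E_0$ by finitely many enlargements as in Lemma~\ref{lem:relax}. Since $\mathsf C(E)$ increases with $E$, the available fields form a vector space, and any finitely many of them lie in one such space.

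\begin{lemma}[Saturation]\label{lem:sat}
Every field in $H^2(\IT^2)^2$ supported in $\overline\omega$ is an $H^2$-limit of available fields.
\end{lemma}

\begin{proof}
Let $M$ be the space of available fields supported in $\overline\omega$. For $a\in\{a_1,a_2,a_3\}$, it is invariant under $D_aG=\dv_H(a\otimes G+G\otimes a)$, because
\[
\lambda^2\dv_H(a\otimes a)-\dv_H\big((\lambda a\mp G/\lambda)\otimes(\lambda a\mp G/\lambda)\big)\to\pm D_aG\qquad(\lambda\to\infty).
\]

For a polynomial $p$ put $T_p\phi=\partial_1(p\phi)$, so that $D_{pe_1}(\phi e_1)=2(T_p\phi)e_1$. One has $T_pT_q-T_qT_p=T_{[p,q]}$ with $[p,q]=p\partial_1q-q\partial_1p$. The polynomials $p$ for which $T_p$ preserves $\{\phi:\phi e_1\in M\}$ thus form a Lie algebra. It contains $1$ and $p_0=x_1^3+x_1x_2$. The identities
\begin{gather*}
[1,q]=\partial_1q,\qquad[x_1,p_0]=2x_1^3,\qquad[x_1^2,x_1^j]=(j-2)x_1^{j+1},\\
[x_1x_2,x_1^jx_2^l]=(j-1)x_1^jx_2^{l+1}
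\end{gather*}
show that it contains all polynomials. Hence $\partial_1(pf)e_1\in M$ for every $p$.

Let $M^\circ$ be the space of distributions annihilating $M$. It is invariant under $\xi\mapsto(\nabla_H\xi+\nabla_H\xi^{\mathsf T})a_i$. The following identities are meant on $\omega$. Every function in $C_c^\infty(\omega)$ is a $C^\infty$-limit of functions $pf$, so $\partial_1\xi_1=0$ for all $\xi\in M^\circ$.

Put $s=\partial_1\xi_2+\partial_2\xi_1$ and $b=2+x_1$. Along with $\xi$, the space $M^\circ$ contains elements equal to $(0,s)$ and to $b\,(s,2\partial_2\xi_2)$. The second one gives $\partial_1(bs)=0$ for all $\xi\in M^\circ$. Applied to $(0,s)$, this yields $\partial_1(b\partial_1s)=0$. The two identities together imply $s=0$, again for all $\xi\in M^\circ$.

Applied to $(0,2b\partial_2\xi_2)$, this gives $\partial_1(b\partial_2\xi_2)=0$. Since also $\partial_1^2\xi_2=\partial_1s-\partial_2\partial_1\xi_1=0$, we get $\partial_2\xi_2=0$. So $\xi$ is an infinitesimal rigid motion on $\omega$. It annihilates $fe_1$, $fe_2$ and $x_2fe_1$, which are $C^\infty$-limits of fields compactly supported in $\omega$. Therefore $\xi=0$ on $\omega$. The Hahn--Banach theorem and the density of $C_c^\infty(\omega)$ among the $H^2$-functions supported in $\overline\omega$ finish the proof.
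\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
By Proposition~\ref{prop:approx} and by Proposition~\ref{prop:local} for the zero solution, a wind brings any state exactly to rest in arbitrarily short time. We may wait at rest and then use Proposition~\ref{prop:approx} again. Hence a wind steers $v_0$ arbitrarily close to any state at any \emph{prescribed} positive time. Apply this to the state $\hat v(T-T_*)$ and the time $T-T_*$, and conclude by Proposition~\ref{prop:local}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nine}]
Take the profiles \eqref{eq:nine}. By the preceding proof there is a wind $g\in\mathcal G$ with $\|S(g)-v_1\|_H<\eps$, and this condition is open in $g$. By Lemma~\ref{lem:sat} we may assume that $g$ takes values in the span of finitely many available fields. Lemma~\ref{lem:relax} then gives $S(g)\in\mathsf R(E_0)$. So the inequality holds for some stress in $L^2(0,T;E_0)$, and by density for one in $C_c^\infty((0,T);E_0)$.
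\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:support}]
Let $g$ and $v$ be given by Theorem~\ref{thm:nine} with $\eps/2$, and put $Z'=Z-Z_g$. If $Z'$ is small in $C([0,T];H_+)$, apply the nonlinear part of Proposition~\ref{prop:stab} with $Z'$ in place of $Z$, with $r_0=0$ and with $f=F(v,v)-F(v+Z',v+Z')$. It yields a small $r\in\IE_1$ such that
\[
V=v+Z'+r=Z+(v-Z_g+r)
\]
is the pathwise solution on $[0,T]$. For $Z'$ small enough, $\|V(T)-v_1\|_H<\eps$. This event has positive probability by Lemma~\ref{lem:gauss}.
\end{proof}

\begin{thebibliography}{BHHS24}

\bibitem[AS05]{AS} A.~A. Agrachev and A.~V. Sarychev, \emph{Navier--Stokes equations: controllability by means of low modes forcing}, J. Math. Fluid Mech. \textbf{7} (2005).

\bibitem[BHHS24]{BHHS} T. Binz, M. Hieber, A. Hussein and M. Saal, \emph{The primitive equations with stochastic wind driven boundary conditions}, J. Math. Pures Appl. \textbf{183} (2024).

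\bibitem[Bog98]{B} V.~I. Bogachev, \emph{Gaussian measures}, Amer. Math. Soc., 1998.

\bibitem[BGN20]{BGN} P.-M. Boulvard, P. Gao and V. Nersesyan, \emph{Controllability and ergodicity of 3D primitive equations driven by a finite-dimensional force}, arXiv:2010.05976.

\bibitem[CT07]{CT} C. Cao and E.~S. Titi, \emph{Global well-posedness of the three-dimensional viscous primitive equations of large scale ocean and atmosphere dynamics}, Ann. of Math. \textbf{166} (2007).

\bibitem[Cor96]{C} J.-M. Coron, \emph{On the controllability of 2-D incompressible perfect fluids}, J. Math. Pures Appl. \textbf{75} (1996).

\bibitem[CC04]{CC} J.-M. Coron and E. Cr\'epeau, \emph{Exact boundary controllability of a nonlinear KdV equation with critical lengths}, J. Eur. Math. Soc. \textbf{6} (2004).

\bibitem[CF96]{CF} J.-M. Coron and A.~V. Fursikov, \emph{Global exact controllability of the 2D Navier--Stokes equations on a manifold without boundary}, Russian J. Math. Phys. \textbf{4} (1996).

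\bibitem[DZ92]{DZ} G. Da Prato and J. Zabczyk, \emph{Stochastic equations in infinite dimensions}, Cambridge Univ. Press, 1992.

\bibitem[EMZ15]{EMZ} L. Escauriaza, S. Montaner and C. Zhang, \emph{Observation from measurable sets for parabolic analytic evolutions and applications}, J. Math. Pures Appl. \textbf{104} (2015).

\bibitem[FT89]{FT} C. Foias and R. Temam, \emph{Gevrey class regularity for the solutions of the Navier--Stokes equations}, J. Funct. Anal. \textbf{87} (1989).

\bibitem[LR95]{LR} G. Lebeau and L. Robbiano, \emph{Contr\^ole exact de l'\'equation de la chaleur}, Comm. Partial Differential Equations \textbf{20} (1995).

\bibitem[LT17]{LT} J. Li and E.~S. Titi, \emph{Existence and uniqueness of weak solutions to viscous primitive equations for a certain class of discontinuous initial data}, SIAM J. Math. Anal. \textbf{49} (2017); arXiv:1512.00700.

\bibitem[Lio97]{L} J.-L. Lions, \emph{On the controllability of distributed systems}, Proc. Natl. Acad. Sci. USA \textbf{94} (1997), 4828--4835.

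\bibitem[LM72]{LM} J.-L. Lions and E. Magenes, \emph{Non-homogeneous boundary value problems and applications}, Vol.~II, Springer, 1972.

\bibitem[LTW92]{LTW} J.-L. Lions, R. Temam and S. Wang, \emph{On the equations of the large-scale ocean}, Nonlinearity \textbf{5} (1992).

\bibitem[NS1]{NS1} \emph{Global controllability of the Navier--Stokes equations with no-slip walls}, preprint, arXiv:2612.21185.

\bibitem[NS2]{NS2} \emph{Small time global controllability of Navier--Stokes equations}, preprint, arXiv:2612.24492.

\bibitem[NS3]{NS3} \emph{Global controllability of the Navier--Stokes equations with a scalar control}, preprint, arXiv:2612.48905.

\bibitem[NS4]{NS4} \emph{Global approximate controllability for the Navier--Stokes equations with finite-dimensional localized forces}, preprint, arXiv:2612.24546.

\bibitem[Ris25]{R} M. Rissel, \emph{Controllability of Boussinesq flows driven by finite-dimensional and physically localized forces}, arXiv:2506.19764.

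\bibitem[Z\"oc26]{Z} T. Z\"ochling, \emph{Global well-posedness of the primitive equations with stochastic wind-driven boundary conditions}, arXiv:2609.11734.

\end{thebibliography}
\end{document}
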